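# Linear degree growth forces linear recurrences in cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the orbits of a cluster automorphism satisfy linear recurrences if and only if their degrees grow at most linearly. This holds for every skew-symmetrizable cluster algebra of geometric type and every periodic mutation sequence. We then prove the conjectures of Galashin and Pylyavskyy on the linearizability and growth of T-systems. We also show that the larger of the dynamical degrees of a cluster automorphism and its inverse is always an algebraic unit.

## 1. Introduction

Consider a seed with variables $x=(x_1,\dots,x_m)$, of which the first $r$ are mutable. Its exchange matrix $\tilde B=(b_{ij})$ has size $m\times r$, with skew-symmetrizable top block $B$. Let $K=\mathbb Q(x)$. Let $U\subset K$ be the upper cluster algebra, the intersection of the Laurent rings over $\mathbb Q$ of all clusters.

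A *cluster automorphism*, or mutation loop, is an automorphism $\varphi$ of $K$ such that $(\varphi(x),\tilde B)$ is obtained from $(x,\tilde B)$ by mutations and a relabelling. For a Laurent polynomial $f$, let $\deg f$ be the largest $\ell^1$-norm of an exponent of $f$. Put
$$d_n=\max_i\deg\varphi^n(x_i)\qquad(n\in\mathbb Z).$$
Up to bounded factors, this is the usual degree of the birational map $\varphi^n$.

### Previous results

Assem, Reutenauer and Smith [ARS] and Keller and Scherotzke [KS] proved that the friezes of an acyclic quiver satisfy linear recurrences exactly when the quiver is Dynkin or affine. Linear recurrences are known for other particular families, including certain period-one quivers [FH] and T-systems of type $\hat A\otimes A$ [P, GP2]. These proofs use explicit conserved quantities or a model special to the family.

On surfaces, linear degree growth forces an invariant rational fibration [DF]. Whether linear degree growth implies linearizability in higher dimension is asked, for example, in [NM, Remark 1]. We answer this for all cluster automorphisms.

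**Theorem A.** *For a cluster automorphism $\varphi$, the following are equivalent.*

- (a) *$d_n=O(n)$ as $n\to+\infty$.*
- (b) *Each sequence $(\varphi^n x_i)_{n\ge0}$ satisfies a linear recurrence with coefficients in $K$ independent of $n$.*
- (c) *For every $f\in U$ there is a monic $P\in U^\varphi[z]$ with simple nonzero roots such that $P(\varphi)f=0$.*
- (d) *At every point of $\mathbb R_{>0}^m$, the values of $\varphi^n(x_i)$ grow at most exponentially.*

*If these hold, the invariant field $K^\varphi$ has transcendence degree at least $m/2$. If none of the integer sequences $\varphi^n(x_i)(1,\dots,1)$ is constant, it suffices to check (d) at $(1,\dots,1)$.*

The theorem of [KS] is a special case, because preprojective dimension vectors of affine quivers grow linearly.

### T-systems

Let $Q$ be a connected bipartite quiver with vertex colours $\epsilon_v\in\{0,1\}$. Let $\Gamma$ be the symmetric adjacency matrix of the arrows from colour 0 to colour 1, and $\Delta$ that of the remaining arrows. The quiver is *recurrent* if mutating all vertices of either colour reverses it. Equivalently, $\Gamma\Delta=\Delta\Gamma$ [GP1]. Its T-system is
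$$T_v(t+1)T_v(t-1)=\prod_{v'}T_{v'}(t)^{\Gamma_{vv'}}+\prod_{v'}T_{v'}(t)^{\Delta_{vv'}},\qquad T_v(\epsilon_v)=x_v,$$
where $T_v(t)$ is defined for $t\equiv\epsilon_v \pmod 2$.

Galashin and Pylyavskyy proved that the system is periodic if both spectral radii are less than 2 [GP1]. They proved that it grows doubly exponentially if one of them exceeds 2 [GP3]. They classified the remaining quivers and conjectured their behaviour in [GP2, Conjecture 3.6.1] and [GP3, Conjecture 1.7]; see also the survey [GI]. They proved these conjectures when all components have type $A$ or $\hat A$, and for twists. We prove them in general, without using the classification.

**Theorem B.** *Let $Q$ be recurrent. Suppose that $\Gamma$ has spectral radius $2$ and $\Delta$ has spectral radius $\delta\le2$.*

1. *If $\delta<2$ (type affine $\boxtimes$ finite), every sequence $(T_v(\epsilon_v+2n))_{n\in\mathbb Z}$ satisfies a linear recurrence. For all positive initial values, $t^{-1}\log T_v(t)$ has a finite positive limit.*
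2. *If $\delta=2$ (type affine $\boxtimes$ affine), then $\deg T_v(t)\asymp t^2$, so the algebraic entropy is zero. For all positive initial values, $t^{-2}\log T_v(t)$ has a finite positive limit.*

### Entropy

Let $\lambda(\varphi)=\lim d_n^{1/n}$. Bellon and Viallet [BV] conjectured that such numbers are algebraic integers. This is false for general birational maps [BDJK]. Ishibashi and Kano [IK] bounded $\lambda(\varphi)$ by spectral radii of integer matrices for loops that are *sign-stable*. We need no stability hypothesis.

**Theorem C.** *For every cluster automorphism, $\Lambda=\max(\lambda(\varphi),\lambda(\varphi^{-1}))$ is an algebraic unit whose conjugates lie in the annulus $\Lambda^{-1}\le|z|\le\Lambda$. If $\tilde B$ has rank $r$, then $\lambda(\varphi)=\lambda(\varphi^{-1})=\Lambda$.*

### Method

Section 3 uses Cao's $F$-invariant [C] to find a monomial map whose iterates all occur as terms of the iterates of a power of $\varphi$. Under linear growth this makes tropical orbits concave in time. Section 4 deduces that, for a suitable valuation, the dynamics approaches a unipotent monomial map exponentially fast. Section 5 then shows that Hankel determinants vanish, by the method of the Borel–Dwork rationality criterion [D]. Sections 6 and 7 prove Theorems B and C.

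## 2. Preliminaries

Write $[a]_+=\max(a,0)$. Let $|\cdot|$ be the $\ell^1$-norm and $e_i$ the standard basis vectors. Fix a positive integer diagonal matrix $D=\operatorname{diag}(D_k)$ with $DB$ skew-symmetric.

We use the following standard results. Several were conjectures in [FZ]; they hold in the skew-symmetrizable case by [GHKK] and [NZ].

**(F1)** Each cluster variable is a Laurent polynomial with nonnegative integer coefficients in each cluster. It is a polynomial in the frozen variables.

**(F2)** With respect to each seed, a cluster monomial $X$ has a $g$-vector $g\in\mathbb Z^r$ and an $F$-polynomial $F\in\mathbb N[y_1,\dots,y_r]$ with constant term 1. The separation formula gives $\deg X\le C(|g|+\deg F)$, where $C$ depends only on the seed.

**(F3)** The $g$-vectors of a cluster form a basis of $\mathbb Z^r$. For each $k$, their $k$-th coordinates are all $\ge0$ or all $\le0$.

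**(F4)** When the reference seed is mutated at $k$, the $g$-vector becomes
$$g'_k=-g_k,\qquad g'_j=g_j+[\varepsilon b_{jk}]_+g_k\quad(j\ne k),\qquad \varepsilon=\operatorname{sign}g_k.\tag{1}$$
The $F$-polynomial satisfies
$$(1+y_k)^{-[-g_k]_+}F(y)=(1+y_k')^{-[g_k]_+}F'(y'),$$
where $y'_k=y_k^{-1}$ and $y'_j=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}$. See [FZ, Proposition 6.8, Conjectures 6.10 and 7.12].

**Lemma 2.1.** *Let $x_kx_k'=P_k$ be an initial exchange relation and let $d>0$. In any cluster variable, the coefficient of $x_k^{-d}$ is divisible by $P_k^d$ in $\mathbb Z[x^{\pm1}]$.*

*Proof.* Substitute $x_k=P_k/x_k'$ and apply (F1). ∎

**Lemma 2.2.** *Let $f\in U$, and suppose $(\varphi^nf)$ satisfies a linear recurrence over $K$ for all large $n$. Let $P$ be the monic characteristic polynomial of least degree of such a recurrence. Then $P\in U^\varphi[z]$, $P(0)\ne0$ and $P(\varphi)f=0$.*

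*Proof.* Minimality gives $P(0)\neq0$ and shows that $P$ is unique. Applying $\varphi$ to the recurrence shifts the sequence, so $\varphi$ fixes the coefficients of $P$. Applying $\varphi^{-n}$ then gives $P(\varphi)f=0$.

Let $R$ be the Laurent ring of any cluster. The $R$-module spanned by the shifts of the sequence embeds in $R^{\deg P}$, so it is finitely generated. Hence the shift satisfies a monic polynomial over $R$. This polynomial is divisible by $P$, so $P\in R[z]$ by Gauss's lemma. ∎

### The easy implications of Theorem A

Clearly (c) implies (b). Under (b), Lemma 2.2 gives monic recurrences with Laurent coefficients, and (a) and (d) follow. To see that (d) implies (a), use (F1) and evaluate at the points with one coordinate $2^{\pm1}$ and the others 1.

Now assume exponential growth only at $\mathbf 1=(1,\dots,1)$, and that none of the integer sequences is constant. Then all variables are mutable. Since $P_k(\mathbf 1)=2$, Lemma 2.1 bounds every coordinate of every exponent of $\varphi^n(x_i)$ below by $-Cn$.

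For each $k$, some point $(\varphi^jx)(\mathbf 1)$ has positive integer coordinates and $k$-th coordinate at least 2. Growth at that point is also at most exponential. This bounds the $k$-th coordinates of the exponents above by $O(n)$, proving (a).

It remains to show that (a) implies (c) and the bound on the transcendence degree.

### Passing to a power

Newton polytopes add under multiplication, so
$$\deg\varphi^nf\le C_f\,d_n\qquad(f\in U).\tag{2}$$

Suppose (c) holds for $\varphi^p$. Take the least common multiple of the polynomials for $f,\varphi f,\dots,\varphi^{p-1}f$, substitute $z^p$, and apply Lemma 2.2. This gives (c) for $\varphi$. Also, $K^{\varphi^p}$ is algebraic over $K^\varphi$, and $\lambda(\varphi^p)=\lambda(\varphi)^p$. So in proving Theorems A and C we may replace $\varphi$ by a power.

We may therefore assume there is no relabelling. We then have seeds $(x^s,\tilde B^s)_{s\in\mathbb Z}$, with seed $s+1$ the mutation of seed $s$ at $k_s$, and a period $L$ such that
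$$k_{s+L}=k_s,\qquad\tilde B^{s+L}=\tilde B^s,\qquad x^{s+L}=\varphi(x^s).$$

Mutations at zero columns of $\tilde B$ commute with all others and cancel in $\varphi^2$. We omit them, so the two monomials in each exchange relation are distinct. If no mutations remain, $\varphi$ has finite order and both theorems are trivial.

## 3. A persistent monomial map

This section makes no growth assumption.

**Proposition 3.1.** *There are $p\ge1$ and $E\in GL_m(\mathbb Z)$ such that the monomial $x^{E^ne_i}$ occurs in $\varphi^{pn}(x_i)$ for all $i$ and all $n\in\mathbb Z$.*

We begin with a quantitative form of Cao's result that a vanishing $F$-invariant implies sign-coherence [C].

**Lemma 3.2.** *For any cluster monomials $X,Y$ there is a constant $C$ such that $g_k(X)g_k(Y)\ge-C$ for every reference seed and every $k$.*

*Proof.* Put $F[z]=\max\{a\cdot z: y^a\text{ occurs in }F\}$. This is nonnegative by (F2). If a vector $h$ is transformed by rule (1), then $Dh$ is transformed by the max-plus version of $y\mapsto y'$. So (F4) gives, with $g=g(X)$,
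$$F_X[Dh]-F'_X[Dh']=D_k\big([-g_k]_+[h_k]_+-[g_k]_+[-h_k]_+\big).\tag{3}$$
The right side is antisymmetric in $g$ and $h$. Hence
$$C=F_X[Dg(Y)]+F_Y[Dg(X)]$$
does not depend on the seed. This is Cao's invariant.

Suppose $g_k(X)<0<g_k(Y)$. Then (3) and nonnegativity give $C\ge F_X[Dg(Y)]\ge|g_k(X)g_k(Y)|$. The opposite case is symmetric. ∎

A *trajectory* is a sequence $(\xi^s)_{s\in\mathbb Z}$ in $\mathbb R^r$ obeying rule (1) along our mutation sequence. Its *pivots* are the numbers $\zeta_s=\xi^s_{k_s}$.

Let $g^s$ be the $g$-vector of the initial monomial $X=x_1\cdots x_r$ with respect to seed $s$. This is a trajectory, and its pivots are nonzero integers by (F3). By periodicity, $g^{s+jL}$ is the $g$-vector of $\varphi^{-j}X$ with respect to seed $s$. So Lemma 3.2 gives constants $C_j$ such that the pivots of $(g^s)$ satisfy
$$\zeta_s\,\zeta_{s+jL}\ge-C_j\qquad\text{for all }s.\tag{4}$$

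For a sign $\varepsilon$, let $E_{s,\varepsilon}$ be the $m\times m$ involution that fixes $e_j$ for $j\ne k=k_s$ and sends $e_k$ to $-e_k+\sum_i[\varepsilon b^s_{ik}]_+e_i$. These matrices are block triangular. A bar denotes the upper left $r\times r$ block. Rule (1) says that $\xi^{s+1}=\bar E_{s,\varepsilon}\xi^s$ whenever $\varepsilon\zeta_s\ge0$.

**Lemma 3.3.** *Suppose an integer trajectory has nonzero pivots with signs $\varepsilon_s$ for $0\le s<nL$. Put $M=E_{0,\varepsilon_0}\cdots E_{nL-1,\varepsilon_{nL-1}}$. Then $x^{Me_i}$ occurs in $\varphi^n(x_i)$, and $x^{M^{-1}e_i}$ occurs in $\varphi^{-n}(x_i)$.*

*Proof.* Add a frozen variable $\tau$ whose row in the exchange matrix is $-(D\xi^0)^T$. By matrix mutation, its row at time $s$ is $-(D\xi^s)^T$.

By (F1) we may set $\tau=0$. The $s$-th exchange relation then keeps only the monomial with exponents $[\varepsilon_sb^s_{ik_s}]_+$. So clusters $0$ and $nL$ become related by the monomial maps $M$ and $M^{-1}$. Setting $\tau=1$ instead recovers the original variables, and by positivity these monomials do not cancel. ∎

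*Proof of Proposition 3.1.* Let $\sigma_n\in\{\pm\}^L$ list the signs of the pivots of $(g^s)$ for $nL\le s<(n+1)L$. By Lemma 3.3, it suffices to find a finite word with arbitrarily high powers occurring in $(\sigma_n)_{n\ge0}$.

By Birkhoff's recurrence theorem, there is a uniformly recurrent infinite word $\omega$ all of whose finite subwords occur in $(\sigma_n)$. Call a position $j\in\{0,\dots,L-1\}$ *steady* if its sign is constant in $\omega$, and *oscillating* otherwise. There is an $\ell$ such that any $\ell$ consecutive letters of $\omega$ show both signs at every oscillating position.

Let $I$ be a long interval on which $(\sigma_n)$ is a subword of $\omega$. For $n\in I$, let $o(n)$ list the pivots $\zeta_{nL+j}$ at the oscillating positions. Each of them lies within $\ell$ periods of a pivot of opposite sign at the same position. By (4), the lists $o(n)$ belong to a finite set independent of $I$.

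Hence there are $n_0<n_0+p$, within a bounded distance of the start of $I$, such that
$$o(n_0+i)=o(n_0+p+i)\qquad(0\le i<r).\tag{5}$$

Consider $\eta^s=g^{s+pL}-g^s$ for $s\ge n_0L$, as long as both times belong to periods indexed by $I$. At a steady position with sign $\varepsilon$, we have $\eta^{s+1}=\bar E_{s,\varepsilon}\eta^s$. At an oscillating position where $\eta^s_{k_s}=0$, we have $\eta^{s+1}=\eta^s$.

Let $\hat\eta^s$ start from $\eta^{n_0L}$ and follow the $L$-periodic linear system that applies $\bar E_{s,\varepsilon}$ at steady positions and the identity at oscillating positions. By (5), during the first $r$ periods we have $\hat\eta=\eta$, and $\hat\eta^s_{k_s}=0$ at the oscillating positions.

The Cayley–Hamilton theorem, applied to the period matrix of this linear system, shows that $\hat\eta^s_{k_s}=0$ at all later oscillating positions. By induction on $s$, we get $\eta=\hat\eta$ throughout the range considered.

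Thus $o(n)$, and hence $\sigma_n$, has period $p$ on $I$ from $n_0$ onward. Since $I$ is arbitrarily long and $p$ is bounded, one word occurs with arbitrarily high powers. ∎

## 4. An attracting normal form

In Sections 4 and 5 we assume $d_n=O(n)$. Weights $w\in\mathbb R^m$ are row vectors. For a Laurent polynomial $f$, let $\operatorname{val}_wf$ be the least value of $we$ over its exponents $e$. Let $\operatorname{in}_wf$ be the sum of the terms attaining it. Both operations extend to $K^\times$.

**Proposition 4.1.** *After replacing $\varphi$ by a power, there are an integer matrix $E=1+N$ with $N^2=0$, an integer weight $w$, and a finite set $S\subset\mathbb Z^m$ such that*
$$\varphi(x_i)=x^{Ee_i}\Big(1+\sum_{a\in S}c_{ia}x^a\Big),\tag{6}$$
*with $wa>0$ and $wNa>0$ for every $a\in S$.*

*Proof.* **Step 1: rational tropical orbits are eventually linear.**

Let $A_i$ be the set of exponents of $\varphi(x_i)$, and put $\Psi(w)_i=\min_{e\in A_i}we$. By positivity, $\Psi$ is invertible and
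$$\Psi^n(w)_i=\operatorname{val}_w\varphi^n(x_i)\qquad(n\in\mathbb Z).$$
In particular, for $n\ge0$ the map $\Psi^n$ has Lipschitz constant $O(n+1)$.

Let $E_0$ be the matrix from Proposition 3.1. Then $\|E_0^n\|=O(n)$. By Kronecker's theorem its eigenvalues are roots of unity, and its Jordan blocks have size at most 2. Passing to a power, we may assume $p=1$ and $E_0+E_0^{-1}=2$. Then, coordinatewise,
$$\Psi(w)+\Psi^{-1}(w)\le wE_0+wE_0^{-1}=2w.$$

So each coordinate of $\Psi^n(w)$ is concave in $n$ and is $O(n)$. The velocity $V(w)=\lim\Psi^n(w)/n$ therefore exists. It is Lipschitz in $w$, and $\Psi(V(w))=V(w)$.

If $w$ is rational, the increments $\Psi^{n+1}w-\Psi^nw$ are monotone and bounded, and they have a common denominator. So they eventually equal $V(w)$.

**Step 2: an open set of linear orbits.**

Let $A_i(v)$ be the subset of $A_i$ on which the weight $v$ is minimal. Choose a rational $w$ that minimizes $\sum_i\#A_i(V(w))$, and put $v=V(w)$.

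Replace $w$ by a late iterate. Then $\Psi^nw=w+nv$ for $n\ge0$, and for some $c>0$,
$$(w+nv)(e'-e)\ge c(n+1)\qquad(n\ge0,\ e\in A_i(v),\ e'\in A_i\setminus A_i(v)).$$
By the Lipschitz bound, the same inequalities hold for $\Psi^nw'$, with $c/2$ in place of $c$, for all $w'$ in a neighbourhood $O$ of $w$. Hence the forward orbit of $w'\in O$ is also its orbit under the map
$$\Psi_v(u)_i=\min_{e\in A_i(v)}ue.$$
This map is injective, because $\Psi(Rv+u)=Rv+\Psi_v(u)$ for large $R$.

Let $w'\in O$ be rational and put $v'=V(w')$. The inequalities give $A_i(v')\subset A_i(v)$, and minimality forces equality. Since $\Psi(v')=v'$, it follows that $\Psi_v(u+v')=\Psi_v(u)+v'$ for all $u$. For large $n$ we therefore have
$$\Psi_v^n(\Psi w')=\Psi_v^n(w')+v'=\Psi_v^n(w'+v').$$
By injectivity, $\Psi w'=w'+v'$.

Shrink $O$ to a nonempty open set on which the minimum over each $A_i$ is attained at a single fixed exponent, which we call $Ee_i$. Put $N=E-1$. For rational $w'\in O$ we have $v'=w'N$. We also have $v'E=v'$, because $Ee_i\in A_i(v')$. Thus $N^2=0$.

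The coefficient of $x^{Ee_i}$ in $\varphi(x_i)$ is 1. To see this, take a weight in $O$ with rationally independent coordinates, and use induction along the mutation sequence. Suppose the lowest terms of a cluster have coefficient 1 and linearly independent exponents. Then the two exchange monomials have distinct lowest exponents, so the next cluster has the same properties.

Now let $w$ be a positive integer multiple of a rational point of $O$, chosen to be integral. We obtain (6), with $wa>0$ on $S$. We take $S$ to contain only exponents that occur for some $i$.

Let $a=e-Ee_i\in S$ with $e\in A_i$. If $e\notin A_i(v)$, then $wNa>0$. If $e\in A_i(v)$, then $w'Na=0$ for all rational $w'\in O$, so $Na=0$. It remains to show that
$$S_0=\{a\in S:Na=0\}$$
is empty.

**Step 3: truncation.**

Let $u$ be a weight with $ua\ge0$ and $uNa=0$ for all $a\in S$. Define $\psi(x_i)$ by deleting from (6) the terms with $ua>0$. The $w$-lowest terms $x^{Ee_i}$ are algebraically independent, so $\psi$ defines a field endomorphism of $K$.

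All the weights $uE^j$ agree on $S$. Hence
$$\operatorname{in}_{uE^j}(\varphi f)=\psi(\operatorname{in}_{uE^{j+1}}f)\qquad(j\in\mathbb Z).$$
This is clear for monomials $f$. It follows for Laurent polynomials because $\psi$ is injective, and then for all $f\in K^\times$.

Iterating gives, for $n\ge0$,
$$\operatorname{in}_u\varphi^nx_i=\psi^nx_i,\qquad x_i=\psi^n(\operatorname{in}_u\varphi^{-n}x_i).$$
So $\psi$ is an automorphism, and $\psi^nx_i=\operatorname{in}_u\varphi^nx_i$ for all $n\in\mathbb Z$. These are Laurent polynomials with nonnegative coefficients, of degree $O(n)$ as $n\to+\infty$. The construction can therefore be applied again to $\psi$.

**Step 4: $S_0$ is empty.**

Suppose not. First truncate with $u=wN$, which keeps exactly $S_0$. The cone spanned by $S_0$ is pointed, because $w$ is positive on $S_0$. So we can truncate again, keeping only the exponents on one extremal ray.

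Let $a_0$ be the primitive vector on that ray, so that $Ea_0=a_0$, and put $t=x^{a_0}$. The resulting automorphism has the form
$$\chi(x^e)=x^{Ee}f_e(t).$$
Here $f_e\in\mathbb Q(t)$ is multiplicative in $e$, and $f_e(0)=1$. The $f_{e_i}$ are polynomials, not all equal to 1.

The field $\mathbb Q(t)$ is algebraically closed in $K$, hence so is its image under $\chi$. This image is contained in $\mathbb Q(t)$, so it equals $\mathbb Q(t)$. Thus $\chi(t)=tf_{a_0}(t)$ has degree one, and $\chi(t)=t/(1+ct)$ for a constant $c$.

The function $\chi^n(t)=t/(1+nct)$ is positive on the positive orthant for every $n\in\mathbb Z$. So $c=0$, and consequently
$$\chi^n(x_i)=x^{E^ne_i}\,f_{e_i}(t)^n\,f_{Ne_i}(t)^{n(n-1)/2}\qquad(n\in\mathbb Z).$$
Linear degree growth forces $f_{Ne_i}=1$. Since $\chi^{-1}(x_i)$ is a Laurent polynomial, we then get $f_{e_i}=1$ for all $i$. This is a contradiction. ∎

## 5. Proof of Theorem A

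Take the normal form of Proposition 4.1. Let $\hat K$ be the completion of $K$ for the discrete valuation $\operatorname{val}=\operatorname{val}_w$, which is trivial on $\mathbb Q$.

### Expansion in geometric progressions

For $n\ge0$ put $u_n(e)=\varphi^{n+1}(x^e)/\varphi^n(x^{Ee})$. This is multiplicative in $e$, and
$$u_n(e_i)=1+\sum_{a\in S}c_{ia}\varphi^n(x^a).\tag{7}$$
We have $wE^na\ge n+1$ for $a\in S$. Induction on $n$ gives
$$\operatorname{val}\varphi^n(x^e)=wE^ne,\qquad\operatorname{val}(u_n(e)-1)\ge n+1.$$

Hence $\theta(e)=\lim_n\varphi^n(x^{E^{-n}e})$ exists. It defines a homomorphism $\mathbb Z^m\to\hat K^\times$ with $\operatorname{val}\theta(e)=we$. Telescoping gives
$$\varphi^n(x^e)=\theta(e)\,\theta(Ne)^n\,\rho_n(e),\qquad\rho_n(e)=\prod_{k\ge n}u_k(e)^{-1}u_k(Ne)^{k-n+1}.\tag{8}$$

Let $\mathcal G=\theta(N\mathbb Z^m)$. Since $N^2=0$, this group has rank at most $m/2$.

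**Lemma 5.1.** *Let $f\in\mathbb Q[x^{\pm1}]$ and $M\ge1$. Then $\varphi^nf=A_n+R_n$ for $n\ge0$, where $\operatorname{val}R_n\ge M(n+1)$ and $A_n$ is a finite sum of sequences $c\lambda^n$ with $c\in\hat K$ and $\lambda\in\mathcal G$.*

*Proof.* Let $\mathcal L$ consist of the finite sums of sequences $c\lambda^n$ with $\lambda\in\mathcal G$, $\operatorname{val}c\ge1$ and $\operatorname{val}\lambda\ge1$. Let $I_M$ consist of the sequences $b$ with $\operatorname{val}b_n\ge M(n+1)$ for all $n$. Put $J_M=\mathcal L+I_M\subset I_1$.

The $\mathbb Q$-vector space $J_M$ is closed under products. It is closed under substitution into power series over $\mathbb Q$ without constant term, because the terms of degree at least $M$ sum to an element of $I_M$. It is also closed under the operator $(\Sigma b)_n=\sum_{k\ge n}b_k$, which sends $c\lambda^n$ to $c\lambda^n/(1-\lambda)$.

We claim that $\rho(e)-1\in J_M$ for all $e$ and $M$. This is clear for $M=1$. Suppose it holds for $M$. By (7) and (8),
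$$u(e_i)-1\in\mathcal L+\mathcal LJ_M\subset J_{M+1}.$$
Hence $\log u(e)\in J_{M+1}$ for every $e$, and
$$\log\rho(e)=-\Sigma\log u(e)+\Sigma^2\log u(Ne)\in J_{M+1}.$$
Exponentiating proves the claim.

Finally, apply (8) to each monomial of $f$, using the claim with a sufficiently large index. ∎

### Vanishing of Hankel determinants

Let $f\in U$ and $H_q=\det(\varphi^{i+j}f)_{0\le i,j<q}$. By (2), $H_q$ is a Laurent polynomial of degree $O(q^2)$. So there is a constant $C$ such that
$$H_q\ne0\ \Longrightarrow\ \operatorname{val}H_q\le Cq^2.\tag{9}$$

Apply Lemma 5.1 with $M>2C$, and let $k$ be the number of progressions in $A_n$. The matrix $(A_{i+j})$ has rank at most $k$, and its entries have valuation at least $-O(q)$. The entries in row $i$ of $(R_{i+j})$ have valuation at least $M(i+1)$.

Expand $H_q$ by multilinearity in the rows. Each nonzero term uses at least $q-k$ rows of $(R_{i+j})$. Therefore
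$$\operatorname{val}H_q\ge\tfrac12M(q-k)^2-O(q).$$
Comparing with (9), we get $H_q=0$ for all large $q$. By Kronecker's criterion, $\sum_n\varphi^n(f)z^n$ is a rational function over $K$. Lemma 2.2 gives a monic minimal polynomial $P\in U^\varphi[z]$ with $P(\varphi)f=0$ and $P(0)\ne0$.

Now apply Lemma 5.1 with $M$ larger than the valuations of all roots of $P$. The rational series $\sum R_nz^n$ converges for $\operatorname{val}z>-M$, so it has no pole there. Hence every pole of $\sum\varphi^n(f)z^n$ is a pole of the same order of $\sum A_nz^n$. So the roots of $P$ are simple and lie in $\mathcal G$. This proves (c).

### Invariants

We have shown that each sequence $(\varphi^nx_i)_{n\in\mathbb Z}$ is a $\hat K$-linear combination of sequences $\lambda^n$ with $\lambda\in\mathcal G$. The group algebra $\hat K[\mathcal G]$ has dimension at most $m/2$. So any collection of more than $m/2$ of these $m$ sequences satisfies a nonzero polynomial relation over $\hat K$, and hence, by linear algebra, over $K$.

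Choose such a relation with the fewest terms and with one coefficient equal to 1. Applying $\varphi$ to its coefficients gives another relation, so the coefficients lie in $K^\varphi$. Setting $n=0$ shows that the corresponding $x_i$ are algebraically dependent over $K^\varphi$. Thus $K$ has transcendence degree at most $m/2$ over $K^\varphi$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $\nu>0$ be the Perron vector of $\Gamma+\Delta$. Since the matrices commute, $\Gamma\nu=2\nu$ and $\Delta\nu=\delta\nu$. The shift $T_v(t)\mapsto T_v(t+2)$ is a cluster automorphism.

### Degree bounds

On each component $C$ of $\Gamma$, write $\nu|_C=w_C\nu^C$, where $w_C>0$ and $\nu^C$ is a positive integer vector. Add a frozen vertex $\tau_C$. For $v\in C$, add $\nu_v^C$ arrows $\tau_C\to v$ if $\epsilon_v=0$, and $\nu^C_v$ arrows $v\to\tau_C$ if $\epsilon_v=1$.

Mutating all vertices of colour 0 creates $(\Gamma\nu^C)_v=2\nu^C_v$ arrows $\tau_C\to v$ for each $v\in C$ of colour 1. So it reverses the whole extended quiver. The next step is the same with the colours exchanged. The resulting cluster variables $\tilde T_v(t)$, for $t\ge0$, satisfy the T-system with the $\Delta$-term at $v\in C$ multiplied by $\tau_C^{\nu^C_v}$.

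Give $\tau_C$ weight $w_C$ and each $x_v$ weight 0. By positivity, the largest weight of a term of $\tilde T_v(t)$ is $\beta(t)\nu_v$, where
$$\beta(0)=\beta(1)=0,\qquad\beta(t+1)+\beta(t-1)=\max\big(2\beta(t),\,1+\delta\beta(t)\big).$$
The sequence $\beta$ is convex and tends to infinity. If $\delta<2$, it is eventually linear. If $\delta=2$, it equals $t(t-1)/2$.

By (F1), all weights in $\tilde T_v(t)$ are nonnegative. The two terms of the initial exchange binomial at $k$ have weights $0$ and $\nu_k$. So if $x_k^{-d}$ occurs in $\tilde T_v(t)$, Lemma 2.1 gives $d\nu_k\le\beta(t)\nu_v$. This bounds all coordinates of the exponents of $T_v(t)$ from below.

By induction on $t$, the largest value of $\nu\cdot e$ over the exponents $e$ of $T_v(t)$ is $\nu_v$. Together these bounds give
$$\deg T_v(t)=O(1+\beta(t))=\begin{cases}O(t),&\delta<2,\\O(t^2),&\delta=2.\end{cases}\tag{10}$$
For $\delta<2$, Theorem A now gives the linear recurrences.

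### Positive solutions

Fix positive initial values. Let $u(t)$ have entries $\log T_v(t)$ at vertices of colour $t \bmod 2$, and 0 elsewhere. Put $y(t)=(\Delta-\Gamma)u(t)$. At vertices of colour $t+1$, set
$$a_v(t)=\log(1+e^{y_v(t)}),\qquad b_v(t)=\log(1+e^{-y_v(t)}),$$
and set both to 0 elsewhere. The T-system becomes
$$u(t+1)+u(t-1)=\Gamma u(t)+a(t)=\Delta u(t)+b(t).\tag{11}$$
Thus $Z(t)=\nu\cdot u(t)$ is convex, with second difference $\nu\cdot a(t)$.

Let $\Pi$ be the orthogonal projection onto $\ker(\Gamma-2)$, and put $\alpha(t)=1+\sum_{s=1}^t|a(s)|$. Diagonalize $\Gamma$ in (11). The components of $u(t)$ with eigenvalue in $(-2,2)$ are $O(\alpha(t))$. Since $u(t)$ is supported on one colour, its components with eigenvalues $2$ and $-2$ agree on that colour. Hence, for $v$ of colour $t$,
$$u_v(t)=2(\Pi u(t))_v+O(\alpha(t)).\tag{12}$$
Moreover,
$$\Pi u(t+1)-\Pi u(t)=\text{const}+\sum_{s=1}^t\Pi a(s).\tag{13}$$

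### The case $\delta<2$

Theorem A(d) gives $Z(t)\le Ct$. By convexity, $\alpha$ is bounded. By (12) and (13), $u_v(t)/t\to\sigma_v$ for a vector $\sigma$ with $\Gamma\sigma=2\sigma$.

Since $a(t)\to0$, we have $y_v(t)\to-\infty$ for $v$ of colour $t+1$. Therefore $(2-\Delta)\sigma\ge0$. The matrix $(2-\Delta)^{-1}$ is nonnegative, so $\sigma\ge0$. The relations $2\sigma=\Gamma\sigma$ and $2\sigma\ge\Delta\sigma$, with connectedness, show that $\sigma$ is either zero or strictly positive.

Finally, $(2-\delta)Z(t)=-\nu\cdot y(t)\to+\infty$. So the convex sequence $Z$ has positive limiting slope, and $\sigma>0$. This proves part 1.

### The case $\delta=2$

**An upper bound.** We first construct one solution of quadratic growth, by a nonlinear Perron–Frobenius argument as in [GG]. Define
$$G(p)_v=\frac1{2\nu_v}\log\Big(e^{\sum_{v'}\Gamma_{vv'}\nu_{v'}p_{v'}}+e^{\sum_{v'}\Delta_{vv'}\nu_{v'}p_{v'}}\Big).$$
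This map is monotone and convex, and it commutes with adding constants. For $c=\max_vG(0)_v$, the set $\{p:G(p)\le p+c\}$ is nonempty, closed, convex and $G$-invariant.

This set is bounded modulo constants. Indeed, if $\min p=0$, then $\nu_{v'}p_{v'}\le2\nu_v(p_v+c)$ for adjacent $v,v'$, and $Q$ is connected.

Brouwer's theorem gives $p$ and a constant $\kappa$ with $G(p)=p+\kappa$. Then $u_v(t)=\nu_v(\kappa t^2+p_v)$ is a solution.

By (10) and positivity, the functions $u_v(t)/t^2$ are uniformly Lipschitz in the logarithms of the initial values. So every solution has $u(t)=O(t^2)$. Convexity of $Z$ then gives $\alpha(t)=O(t)$.

**Existence of the limit.** Let $W=\operatorname{im}(\Delta-\Gamma)$. This space is nonzero, because $\Gamma$ and $\Delta$ have no common edge. It is the direct sum of its two colour components. By (11),
$$y(t+1)+y(t-1)=\Gamma y(t)+(\Delta-\Gamma)a(t),$$
and the right side depends only on $y(t)$. So the map
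$$Y:\ y(0)+y(1)\mapsto y(2)+y(3)$$
is a composition of shears and sign changes of $W$. It preserves Lebesgue measure.

Since $\nu\cdot y(t)=0$, we have
$$\nu\cdot a(t)=\nu\cdot b(t)=\sum_{\epsilon_v\equiv t+1}\nu_v\log\big(2\cosh(y_v(t)/2)\big).\tag{14}$$
Thus $h=\nu\cdot a(0)+\nu\cdot a(1)$ is a positive, proper, continuous function on $W$. The bound on $\alpha$ shows that the $Y$-invariant function
$$H=\limsup_n\frac1n\sum_{j<n}h\circ Y^j$$
is finite everywhere.

Orbits in $W_C=\{H\le C\}$ spend asymptotically at least half their time in the compact set $\{h\le2C\}$. By Birkhoff's ergodic theorem, the frequency of visits to this compact set is an integrable function on $W$. Hence $W_C$ has finite measure.

Applying the ergodic theorem on $W_C$ to $\min(h,R)$, and letting $R\to\infty$, shows that $h$ is integrable on $W_C$. So the averages of $h$ converge almost everywhere on $W$. Consequently $Z(t)/t^2\to H/4$ for almost all initial values.

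By the uniform Lipschitz bound, $Z(t)/t^2$ converges for all initial values. The limit is positive by (14). It is not a constant function of the initial values, since each $W_C$ has finite measure and $W$ does not.

**Individual vertices.** On each component of $\Gamma$, the vector $\Pi u(t)$ is proportional to $\nu$. So (12) and (13) give
$$u_v(t)/\nu_v-u_{v'}(t+1)/\nu_{v'}=O(t)$$
for every edge $vv'$ of $\Gamma$ with $v$ of colour $t$. By (14), the same argument applies to $\Delta$, with $b$ in place of $a$.

By connectedness, all these ratios agree up to $O(t)$. Hence $u_v(t)=c_vZ(t)+O(t)$, where $c_v>0$ depends only on $Q$ and $v$.

So $t^{-2}\log T_v(t)$ has a positive limit. Comparing two initial points with different limits gives $\deg T_v(t)\ge ct^2$ for large $t$ and some $c>0$. With (10), this proves part 2. ∎

## 7. Proof of Theorem C

Let $\Phi:\xi^0\mapsto\xi^L$ be the piecewise linear map defined by the trajectories of Section 3. Put
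$$\lambda_\pm=\limsup_{n\to\infty}|g^{\pm nL}|^{1/n}.$$
We first compare these rates with degree growth, in the spirit of [IK].

**Step 1: $\Lambda=\max(\lambda_+,\lambda_-)$.**

The space $\mathbb R^r$ is covered by the closures of the open cones on which the first $nL$ pivots have fixed nonzero signs. On each such cone, $\Phi^n=\bar M^{-1}$, with $M$ as in Lemma 3.3. That lemma gives, in the $\ell^1$ operator norm,
$$\|M\|\le d_n,\qquad\|M^{-1}\|\le d_{-n}.\tag{15}$$
So $\lambda_+\le\lambda(\varphi^{-1})$ and $\lambda_-\le\lambda(\varphi)$.

Conversely, let $X$ be a mutable variable of seed $nL$. By (F3), its $g$-vector with respect to seed $s$ has norm at most $|g^{s-nL}|$. Its $F$-polynomial with respect to seed $nL$ is 1. Sum (3) along the mutation sequence with $h=g^s$, recalling that $g^0=(1,\dots,1)$. For the $F$-polynomial in the initial seed, this gives
$$\deg F_X\le F_X[Dg^0]\le C\sum_{0\le s<nL}|g^{s-nL}|\,|g^s|.$$
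By (F2), $\lambda(\varphi)\le\max(\lambda_+,\lambda_-)$. The same holds for $\varphi^{-1}$, which proves the equality.

**Step 2: full rank.**

Matrix mutation can be written as
$$\tilde B^{s+1}=E_{s,\varepsilon}\,\tilde B^s\,D^{-1}\bar E_{s,\varepsilon}^TD$$
by [BFZ, (3.2)]. Hence $M\tilde B=\tilde BD^{-1}(\bar M^{-1})^TD$.

If $\tilde B$ has rank $r$, this gives $\|\bar M^{-1}\|\le Cd_n$, so $\lambda_+\le\lambda(\varphi)$. By Step 1, $\Lambda=\lambda(\varphi)$. By symmetry, $\Lambda=\lambda(\varphi^{-1})$.

**Step 3: a tropical eigenvector.**

We return to arbitrary rank. If $\Lambda=1$ there is nothing to prove. Replacing $\varphi$ by its inverse if necessary, assume $\Lambda=\lambda_+>1$.

For $1<\mu<\Lambda$, the sequence $\mu^{-n}|g^{nL}|$ is unbounded. At each $n$ where it attains a new maximum,
$$|g^{(n-j)L}|\le\mu^{-j}|g^{nL}|\qquad(0\le j\le n).$$
Let $\mu\to\Lambda$, choosing such $n$ with $|g^{nL}|\to\infty$. Along a subsequence, $g^{nL}/|g^{nL}|$ converges to a unit vector $\xi$ satisfying
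$$|\Phi^{-j}\xi|\le\Lambda^{-j}\qquad(j\ge0).\tag{16}$$

Dividing (4) by $|g^{nL}|^2$ and passing to the limit, we find that the pivots of $\xi$ satisfy $\zeta_s\zeta_{s+jL}\ge0$ for all $s$ and $j$. So there are $L$-periodic signs $\varepsilon_s$ with $\varepsilon_s\zeta_s\ge0$ for all $s\in\mathbb Z$.

The vectors whose trajectories satisfy these inequalities form a closed convex invariant cone $\mathcal C$. On $\mathcal C$, the map $\Phi$ agrees with a single matrix $A\in GL_r(\mathbb Z)$.

Let $W$ be the span of the vectors $A^j\xi$. The eigenvalues of $A|_W$ have modulus at least $\Lambda$ by (16), and at most $\Lambda$ by (15).

The cone $\mathcal C\cap W$ contains no line through the origin. A vector on such a line would have all pivots zero, so it would be fixed by $A$. Brouwer's theorem now gives an eigenvector $\eta\in\mathcal C\cap W$ with positive eigenvalue. Therefore
$$\Phi(\eta)=A\eta=\Lambda\eta.$$
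Since $A\in GL_r(\mathbb Z)$, the number $\Lambda$ is an algebraic unit.

For every $n$, the vector $\eta$ lies in one of the closed cones of Step 1. So $\Lambda^n$ is an eigenvalue of an integer matrix $\bar M^{-1}$, with $M$ satisfying (15). Each conjugate $\Lambda'$ of $\Lambda$ therefore satisfies $d_n^{-1}\le|\Lambda'|^n\le d_{-n}$. Taking $n$-th roots and letting $n\to\infty$ completes the proof. ∎
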